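\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Claim}{Claim}[section]
\newtheorem{Corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{DefinitionAux}{Definition}[section]
\newenvironment{Definition}{\begin{DefinitionAux}}{\ $\Box$\end{DefinitionAux}}

\newcommand{\e}{\varepsilon}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Maj}{\mathrm{Maj}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ba}{\bar{a}}
\newcommand{\bb}{\bar{b}}

\begin{document}

\title{On Logics for Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a logic with decidable syntax that defines exactly the
polynomial-time queries on unordered finite structures. Under the standard
derandomization hypothesis, promise-BPP $=$ promise-P, its formulas translate
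effectively into deterministic polynomial-time machines. This is a conditional
positive answer to the question of Chandra and Harel, in the version where the
machines need not carry clocks. Under the same hypothesis, a single logic with
clocks captures polynomial time on every class that has a polynomial-time
canonical labelling. On the other hand, relative to some oracle there is no
logic for polynomial time, unless graph isomorphism is in BPP.
\end{abstract}

\section{Introduction}

All structures considered here are finite and nonempty, vocabularies are finite
and relational, and classes are closed under isomorphisms. Following [G], we
call $\rho$ an $r$-ary \emph{global relation} on a class $K$ if it provides an
$r$-ary relation $\rho_A$ on each $A\in K$ and isomorphisms respect these
relations. Properties of structures are the case $r=0$. A structure of
cardinality $n$ is \emph{numbered} if its universe is $\{1,\ldots,n\}$. We
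identify a numbered structure with its code, which is the string $1^n0$ followed
by the truth tables of the relations. A global relation $\rho$ on $K$ is
\emph{PTIME} if some polynomial-time machine decides, for all numbered $A\in K$,
whether $\ba\in\rho_A$.

Gurevich and Shelah [GS] found a finitely axiomatizable class of rigid
structures, the odd multipedes, on which finite-variable infinitary logic with
counting defines no linear order. These structures do have a PTIME linear order,
by the canonization methods of [BL]. Thus multipedes, like the graphs of [CFI],
separate fixed-point logic with counting from PTIME. Rank logic [Li] and,
recently, choiceless polynomial time with counting [O] have been separated from
PTIME as well. The question behind this work was asked by Chandra and Harel
[CH]: can the PTIME global relations be enumerated effectively? Gurevich [G]
asked whether any logic captures PTIME, and conjectured that none does; see the
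survey [Gr1]. As Nash, Remmel and Vianu [NRV] explain, the question has two
versions.

\begin{Definition}
A \emph{logic} has, uniformly for every vocabulary $\Upsilon$ and arity $r$, a
decidable set of formulas. Each formula defines an $r$-ary global relation on
the class of all $\Upsilon$-structures. The logic is \emph{P-bounded} if some
algorithm translates every formula into a deterministic machine that computes
the relation and runs in polynomial time. It is \emph{clocked} (effectively
P-bounded, in [NRV]) if the algorithm also outputs a polynomial that bounds the
running time. Such a logic \emph{captures PTIME on $K$} if every PTIME global
relation on $K$ is defined on $K$ by a formula. It \emph{captures PTIME} if, for
every $\Upsilon$, it does so on the class of all $\Upsilon$-structures.
\end{Definition}

A P-bounded logic capturing PTIME amounts to a recursive list of polynomial-time
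machines that compute all PTIME global relations and nothing else. We prove that
such a logic exists if promise-BPP $=$ promise-P (Theorem~\ref{main}). The logic
itself does not depend on the hypothesis, and no hypothesis is needed if the
machines may toss coins (Theorem~\ref{coins}). There is a similar result for
logarithmic space (Theorem~\ref{space}).

We take Gurevich's conjecture to be about clocked logics, and we do not refute
it. Our translation does output a polynomial. But for formulas with only
finitely many models, up to isomorphism, the machine may exceed that polynomial
on finitely many inputs. With clocks, and under the same hypothesis, we obtain
one logic that captures PTIME on all classes with a polynomial-time canonical
labelling (Theorem~\ref{clock}). In particular, it defines every PTIME linear
order on every class of rigid structures.

Section~4 accounts for both limitations of Theorem~\ref{main}. A relativizing
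proof without the hypothesis would put graph isomorphism in BPP
(Theorem~\ref{iso}). A relativizing proof with clocks would reduce graph
canonization, nonuniformly, to graph isomorphism (Theorem~\ref{pivot}). It is an
open problem whether a logic for PTIME yields an efficient isomorphism test or
canonization [Gr2, Section~1.4]. Theorem~\ref{iso} gives such implications when
logics exist relative to all oracles. Dahan and Dawar [DD] constructed an oracle
of the opposite kind, with a logic for PTIME and with P $\neq$ NP.

We know of two earlier sufficient conditions for the existence of a P-bounded
logic capturing PTIME. One is a polynomial-time canonical labelling of graphs;
Babai's algorithm [B] is quasipolynomial. The other is a $p$-optimal proof
system for the tautologies, which is conjectured not to exist. Chen and Flum
[CF] proved that such a system exists exactly when a certain logic of Blass and
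Gurevich [G] is P-bounded. In that logic, a formula can hold in $A$ only if it
is order-invariant on all structures up to the size of $A$. Eickmeyer and Grohe
[EG] used random orders to capture BPP. As they point out, their syntax is
undecidable, so that derandomization does not turn their result into a logic for
PTIME.

Our construction is short. It combines random orders with the Blass--Gurevich
device of switching off a bad formula, delayed in the manner of Ladner [La];
compare [NRV]. The new point is that order-invariance need not be verified at
the size of the input. The majority vote over all orders is invariant in any
case, and it is expensive only on inputs which prove that the formula is bad.

We end this section with the known facts that will be used. A \emph{clocked
machine} is a machine together with a polynomial that cuts off its computations.
LFP is least fixed-point logic.

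\begin{Theorem}[{[I1, V]}]\label{IV}
LFP is a clocked logic, and it captures PTIME on the class of all linearly
ordered structures of any given vocabulary.
\end{Theorem}

We use the derandomization hypothesis in the following form.
\begin{description}
\item[(D)] There is a deterministic polynomial-time algorithm which, given a
Boolean circuit $C$ and a positive integer $m$ in unary, outputs a rational
within $1/m$ of the fraction of inputs accepted by $C$.
\end{description}
It is well known that (D) is equivalent to promise-BPP $=$ promise-P; see [Go].
It follows from P $=$ NP, and also from a widely believed circuit lower bound.

\begin{Theorem}[{[IW]}]\label{IW}
Suppose that, for some $\delta>0$, a language decidable in time $2^{O(n)}$
requires circuits of size $2^{\delta n}$ for all large $n$. Then (D) holds.
\end{Theorem}

\section{Random Copies}

Assume (D) throughout this section. Fix an algorithm as in (D) and a polynomial
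bound on its running time.

\subsection{Preliminaries}

Let $A$ be a numbered structure of cardinality $n$. A \emph{copy} of $A$ is a
numbered structure isomorphic to $A$. If $\pi$ is a permutation of
$\{1,\ldots,n\}$, then $\pi A$ is the image of $A$ under $\pi$. The notation
$\Prob_\pi$ refers to a uniformly random $\pi$. The distribution of $\pi A$
depends only on the isomorphism type of $A$.

\begin{Lemma}\label{est}
From a clocked machine $M$ one can compute a clocked machine which, given a
numbered structure $A$, a string $z$ and a positive integer $m$ in unary,
outputs a rational within $1/m$ of $\Prob_\pi[M\mbox{ accepts }(A,z,\pi)]$.
\end{Lemma}

\begin{proof}
Let $k$ be least with $2^k\geq2mn^2$. Split $nk$ random bits into $n$
\emph{keys} of length $k$, and let $\pi(i)$ be the rank of the $i$th key, ties
being resolved by index. The keys are distinct with probability at least
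$1-n^22^{-k}$, and conditionally on this event $\pi$ is uniform. So this way of
drawing $\pi$ changes the probability of acceptance by at most $1/(2m)$.

The usual simulation of machines by circuits gives, in polynomial time, a
circuit that reads the $nk$ bits and outputs the answer of $M$. Apply (D) to
this circuit with accuracy $1/(2m)$. A time bound for the whole procedure can be
computed from $M$ and its clock.
\end{proof}

The estimate may depend on the numbering of $A$ even when the probability does
not. Therefore comparing the estimate with a threshold need not define a
property of structures. We will get around this difficulty in two ways, one in
the next subsection and one in Section~3.1.

\subsection{Leaders}

\begin{Definition}
Let $T$ be a nonzero polynomial with natural coefficients. A \emph{copier} of
width $T$ is a clocked machine that maps every numbered structure $A$ of a given
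vocabulary to a set $\kappa(A)$ of at most $T(n)$ copies of $A$. Here $n$ is the
cardinality of $A$. The \emph{weight} of a string $u$ at $A$ is
\[ w(A,u)=\Prob_\pi[\mbox{some member of $\kappa(\pi A)$ begins with $u$}]. \]
It depends only on $u$ and the isomorphism type of $A$.
\end{Definition}

Fix a copier. Write $T$ for $T(n)$ and put $\e=1/(8T)$. Let $\tilde w(A,u)$ be
the estimate of $w(A,u)$, with error at most $\e$, given by Lemma~\ref{est}.

\begin{Definition}
A numbered structure $Z$ is a \emph{leader} if $\tilde w(Z,Z)\geq6\e$.
\end{Definition}

The estimate is made at $Z$ itself. Thus the status of $Z$ does not depend on
the copy from which we happen to reach it. The next proof uses the familiar
search for heavy prefixes, as in [KuM].

\begin{Lemma}\label{all}
Given $A$, one can compute in polynomial time the set of all leaders isomorphic
to $A$.
\end{Lemma}

\begin{proof}
Let $d$ be the length of the code of $A$. Let $U_0$ consist of the empty string
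and, for $j<d$, put
\[ U_{j+1}=\{ub : u\in U_j,\ b\in\{0,1\},\ \tilde w(A,ub)\geq4\e\}. \]
For $j\geq1$, every member of $U_j$ has weight at least $3\e$ at $A$. The
weights of all strings of length $j$ add up to at most $T$. Hence $U_j$ has at
most $3T^2$ members, and $U_d$ is computed in polynomial time. The members of
$U_d$ have positive weight and therefore are copies of $A$.

Let $Z$ be a leader isomorphic to $A$. Every prefix $u$ of $Z$ satisfies
\[ w(A,u)\geq w(A,Z)=w(Z,Z)\geq5\e, \]
so that $\tilde w(A,u)\geq4\e$. Thus $Z\in U_d$. It remains to output the
members $Z$ of $U_d$ with $\tilde w(Z,Z)\geq6\e$.
\end{proof}

\begin{Theorem}\label{lead}
From a copier and its width $T$ one can compute a clocked machine for a function
$A\mapsto A^*$ with the following properties.
\begin{enumerate}
\item Either $A^*$ is the symbol $\bot$, or $A^*$ is a copy of $A$ and
$w(A,A^*)\geq1/(2T)$.
\item If $A$ and $B$ are isomorphic then $A^*=B^*$.
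\item If some copy $Z$ of $A$ has $w(A,Z)\geq1/T$ then $A^*\neq\bot$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Let $A^*$ be the lexicographically first leader isomorphic to $A$, or $\bot$ if
there is none. The second property is clear, and the first holds because a
leader $Z$ has $w(Z,Z)\geq5\e$. If $Z$ is as in the third, then
$\tilde w(Z,Z)\geq7\e$ and $Z$ is a leader. The proofs of Lemmas~\ref{est}
and~\ref{all} give the machine and its clock effectively.
\end{proof}

\section{Existence}

\subsection{Majorities}

Let $\phi(x_1,\ldots,x_r)$ be an LFP formula of vocabulary $\Upsilon\cup\{<\}$,
where $<$ is a new symbol. For an $\Upsilon$-structure $A$ and a tuple $\ba$,
let $\mu_\phi(A,\ba)$ be the fraction of linear orders $<$ on $A$ such that
$(A,<)\models\phi(\ba)$.

\begin{Definition}
A \emph{flaw} of $\phi$ is a pair $(A,\ba)$ with $0<\mu_\phi(A,\ba)<1$. Its
\emph{size} is the cardinality of $A$. If $f$ is the least size of a flaw of
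$\phi$, then the \emph{horizon} of $\phi$ is $h(\phi)=2^{2^f}$. If $\phi$ has no
flaws then $h(\phi)=\infty$.
\end{Definition}

\begin{Definition}
The $\Upsilon$-formulas of the logic $\Maj$ are all LFP formulas of vocabulary
$\Upsilon\cup\{<\}$. A tuple $\ba$ satisfies $\phi$ in an $\Upsilon$-structure
$A$ of cardinality $n$ if $\mu_\phi(A,\ba)>1/2$ and $n<h(\phi)$.
\end{Definition}

The syntax is decidable and satisfaction is invariant under isomorphisms, so
$\Maj$ is a logic.

\begin{Lemma}\label{exact}
The formulas of $\Maj$ define exactly the PTIME global relations.
\end{Lemma}

\begin{proof}
If $\phi$ has no flaws, evaluate it under the order given by the numbering of
the input. If $\phi$ has a flaw, then only finitely many numbered inputs satisfy
it. In both cases the relation is PTIME.

Conversely, let $\rho$ be a PTIME global relation on all $\Upsilon$-structures.
By Theorem~\ref{IV}, some LFP formula $\phi$ defines $\rho_A$ in every ordered
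structure $(A,<)$. This formula has no flaws and defines $\rho$ in $\Maj$.
\end{proof}

We cannot decide whether a formula has a flaw, so this proof does not give a
translation into machines. We can decide, however, whether a given input lies
beyond the horizon.

\begin{Lemma}\label{hor}
From $\phi$ one can compute a clocked machine which, given $n$ in unary, decides
whether $n\geq h(\phi)$.
\end{Lemma}

\begin{proof}
The answer is negative if $n<4$. Otherwise compute
$m=\lfloor\log_2\log_2n\rfloor$. The answer is positive exactly when $\phi$ has
a flaw of size at most $m$. Going through all numbered structures of cardinality
at most $m$, with all tuples and all orders, takes at most $2^{(m+1)^c}$ steps,
where $c$ is computable from $\phi$. From $c$ we can compute $c'$ such that
$(m+1)^c\leq2^m+c'$ for all $m$. Since $2^{2^m}\leq n$, the search takes at most
$2^{c'}n$ steps.
\end{proof}

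\begin{Theorem}\label{main}
Assume (D). Then $\Maj$ is a P-bounded logic that captures PTIME.

Moreover, along with the machine for $\phi$ one can compute a polynomial
$p_\phi$ that bounds its running time on all but finitely many inputs. If $\phi$
is satisfied in arbitrarily large structures, the bound holds on all inputs.
\end{Theorem}

\begin{proof}
By Lemma~\ref{exact}, it suffices to give the translation. Let the input be
$(A,\ba)$, where $A$ has cardinality $n$, and put $\mu=\mu_\phi(A,\ba)$. The
machine for $\phi$ works as follows.
\begin{enumerate}
\item If $n\geq h(\phi)$, reject.
\item Compute a rational $\tilde\mu$ with $|\tilde\mu-\mu|\leq1/8$. If
$\tilde\mu>3/4$, accept. If $\tilde\mu<1/4$, reject.
\item Otherwise compute $\mu$ exactly by going through all $n!$ orders. Accept
if and only if $\mu>1/2$.
\end{enumerate}
Step~1 uses Lemma~\ref{hor}. Step~2 uses Lemma~\ref{est}, applied to a clocked
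machine that evaluates $\phi$ under the order $\pi(x)<\pi(y)$. Thus we can
compute from $\phi$ the whole machine, and also a polynomial $p_\phi$ that
bounds the time of Steps~1 and~2.

Every answer is correct. This is clear at Steps~1 and~3. At Step~2 we have
$n<h(\phi)$; acceptance implies $\mu>5/8$, and rejection implies $\mu<3/8$.

Suppose that some input reaches Step~3. Then $1/8\leq\mu\leq7/8$, so this input
is a flaw of $\phi$ and $h(\phi)$ is finite. In particular, $\phi$ is not
satisfied in arbitrarily large structures. Every input that reaches Step~3 has
passed Step~1 and so has cardinality less than $h(\phi)$. There are only
finitely many such inputs. Hence the running time is at most $p_\phi(n)+c_\phi$
for some constant $c_\phi$.
\end{proof}

The nonexistence of a P-bounded logic for PTIME was known to imply P $\neq$ NP.
Theorems~\ref{IW} and~\ref{main} give a stronger consequence, and one that is
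generally believed to be false.

\begin{Corollary}
Suppose that no P-bounded logic captures PTIME. Then (D) fails. Consequently,
for every $\delta>0$, every language decidable in time $2^{O(n)}$ has circuits
of size less than $2^{\delta n}$ for infinitely many $n$.
\end{Corollary}

The next theorem is unconditional.

\begin{Theorem}\label{coins}
Every formula of $\Maj$ can be translated effectively into a probabilistic
machine that computes its relation with error probability less than $2^{-n}$ on
structures of cardinality $n$. The running time of the machine is polynomial in
the worst case over all coin tosses.
\end{Theorem}

\begin{proof}
Change Step~2 as follows. Draw $2n$ independent orders by means of keys, as in
Lemma~\ref{est}, each within statistical distance $1/8$ of uniform. If
$\phi(\ba)$ has the same truth value under all of them, output that value.

Once Step~1 is passed, a uniform order gives the wrong value with probability at
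most $1/2$. So the machine errs with probability at most $(5/8)^{2n}<2^{-n}$. It
reaches Step~3 only if two orders disagree, and then the input is a flaw. As
before, this is possible for only finitely many inputs.
\end{proof}

For logarithmic space we need a space-bounded form of (D).
\begin{description}
\item[(D$'$)] Some logspace machine, given $s$ in unary, prints a nonempty list
of $s$-bit strings such that every circuit of size at most $s$ accepts a
fraction of the list that is within $1/10$ of its acceptance probability.
\end{description}
By [KvM], (D$'$) holds if, for some $\delta>0$, a language decidable in linear
space requires circuits of size $2^{\delta n}$ for all large $n$.

\begin{Theorem}\label{space}
Assume (D$'$). There is a logic whose formulas define exactly the logspace
computable global relations and can be translated effectively into logspace
machines.
\end{Theorem}

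\begin{proof}
Deterministic transitive closure logic translates effectively into logspace
machines and defines all logspace computable global relations on ordered
structures [I2]. Use it in place of LFP. The proof of Lemma~\ref{exact} carries
over, and the search for flaws takes space $(\log\log n)^{O(1)}$.

For Step~2, take keys so long that the resulting order is within statistical
distance $1/40$ of uniform. Let $s$ be a polynomial bound on the size of the
circuit that evaluates $\phi(\ba)$ from the keys. Average the truth value of
$\phi(\ba)$ over the list for $s$. The error is at most $1/10+1/40=1/8$. Any bit
of the list, and hence any comparison of two keys, can be recomputed in
logarithmic space when needed. Step~3 is again reached by only finitely many
inputs.
\end{proof}

\subsection{Clocks}

\begin{Definition}
Let $\lambda$ assign to every numbered structure a permutation of its universe.
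Then $\lambda$ is a \emph{canonical labelling} of a class $K$ if
$\lambda(A)A=\lambda(B)B$ whenever $A$ and $B$ are isomorphic numbered members
of $K$.
\end{Definition}

It is well known that a polynomial-time canonical labelling of $K$ gives an
enumeration of the PTIME properties on $K$. That enumeration has the labelling
built in and need not be invariant outside $K$. To treat all classes at once, we
must give an invariant meaning to arbitrary labelling algorithms, correct or
not. Leaders serve this purpose.

\begin{Theorem}\label{clock}
Assume (D). There is a clocked logic that captures PTIME on every class with a
polynomial-time canonical labelling.
\end{Theorem}

\begin{proof}
An $r$-ary $\Upsilon$-formula is a pair $(M,\phi)$, where $M$ is a clocked
machine and $\phi(x_1,\ldots,x_r)$ is an LFP formula of vocabulary
$\Upsilon\cup\{<\}$. Let $\lambda(A)$ be the output of $M$ on $A$ if this output
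is a permutation of the universe, and the identity otherwise. Then
$\kappa(A)=\{\lambda(A)A\}$ gives a copier of width~1. Let $A\mapsto A^*$ be the
function of Theorem~\ref{lead}. It is invariant under isomorphisms, so it
extends to structures that are not numbered.

Say that $\ba$ satisfies $(M,\phi)$ in $A$ if $A^*\neq\bot$ and there is an
isomorphism $\theta$ from $A$ to $A^*$ with $(A^*,<)\models\phi(\theta\ba)$.
Here $<$ is the natural order. This defines a global relation.

\begin{Claim}
If $A$ is numbered and $A^*\neq\bot$, then the set of images of $\ba$ under the
isomorphisms from $A$ to $A^*$ can be computed in polynomial time.
\end{Claim}

\begin{proof}
Put $\theta_\pi=\lambda(\pi A)\pi$ and, for every $r$-tuple $\bb$,
\[ q(\bb)=\Prob_\pi[\theta_\pi A=A^*\mbox{ and }\theta_\pi\ba=\bb]. \]
If $\bb$ is not an image of $\ba$ then $q(\bb)=0$.

For an automorphism $\alpha$ of $A$ we have $\pi\alpha A=\pi A$ and hence
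$\theta_{\pi\alpha}=\theta_\pi\alpha$. It follows that all isomorphisms from $A$
to $A^*$ are equally likely values of $\theta_\pi$. Their total probability is
$w(A,A^*)\geq1/2$. They are divided equally among the images of $\ba$, of which
there are at most $n^r$. So $q(\bb)\geq1/(2n^r)$ for every image $\bb$. Now
estimate every $q(\bb)$ within $1/(8n^r)$ by Lemma~\ref{est}.
\end{proof}

To evaluate $(M,\phi)$, compute $A^*$ and reject if it is $\bot$. Otherwise
compute the images of $\ba$ and evaluate $\phi$ at each of them. All the time
bounds are computable from $(M,\phi)$, so the logic is clocked.

Let $M$ compute a canonical labelling $\lambda$ of $K$, and let a clocked
machine $N$ compute a global relation $\rho$ on $K$. For numbered $A\in K$, the
copy $\lambda(A)A$ has weight~1, so that $A^*\neq\bot$. By Theorem~\ref{IV},
there is a formula $\phi$ such that, for all numbered $B$, we have
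$(B,<)\models\phi(\bb)$ exactly when $N$ accepts $(B,\bb)$. Since $A^*\in K$
whenever $A\in K$, the formula $(M,\phi)$ defines $\rho$ on $K$.
\end{proof}

\begin{Corollary}
Assume (D). If a PTIME global relation linearly orders every member of a class
$K$, then the logic of Theorem~\ref{clock} captures PTIME on $K$. In particular,
it defines that order.
\end{Corollary}

\begin{proof}
Sending each element to its position in the order is a polynomial-time canonical
labelling of $K$.
\end{proof}

\section{Oracles}

\subsection{Preliminaries}

Relative to an oracle, the syntax of a logic, its translation and all machines
may consult the oracle. In this section a \emph{structure} is, unless the
contrary is said, a numbered structure with two binary relations. Graphs are
structures whose second relation is empty.

An oracle $O$ is a set of binary strings. For $c\geq1$, its \emph{column} $c$ is
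the set of structures $A$ with $1^c0A\in O$. Strings beginning with $0$ are used
to store samples. An \emph{$s$-sample} is a list of $1000s$ strings of length
$s$. For each $s\geq1$, the oracle \emph{stores} one $s$-sample: its $1000s^2$
bits are the answers of $O$ on the first $1000s^2$ strings of length $s+20$. All
these strings begin with $0$.

An \emph{$s$-circuit} is a circuit with oracle gates whose description, listing
all inputs, gates and wires, has at most $s$ bits. There are fewer than
$2^{s+1}$ such circuits. Each of them reads an initial segment of an $s$-bit
string and queries only strings of length at most $s$.

\begin{Definition}
An $s$-sample is \emph{good} for $O$ if every $s$-circuit, with oracle $O$,
accepts a fraction of the sample that is within $1/10$ of its acceptance
probability. An oracle is \emph{fair} if all samples that it stores are good for
it.
\end{Definition}

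Whether an $s$-sample is good for $O$ depends only on the strings of length at
most $s$ in $O$. The $s$-sample itself is stored at a greater length.

\begin{Lemma}\label{good}
For any collection of at most $2^{3s}$ oracles, some $s$-sample is good for all
of them.
\end{Lemma}

\begin{proof}
Choose the sample at random. By Hoeffding's inequality, it fails for a given
circuit and oracle with probability at most $2e^{-20s}$. Finally,
$2^{s+1}\cdot2^{3s}\cdot2e^{-20s}<1$.
\end{proof}

Relative to a fair oracle, the stored samples give promise-BPP $=$ promise-P,
and hence (D). The proof of Theorem~\ref{main} relativizes, with clocked oracle
machines in place of LFP formulas. Thus, relative to every fair oracle, some
P-bounded logic captures PTIME.

\subsection{Black Boxes}

Let $\OO$ be either the family of all oracles or the family of fair oracles. A
\emph{stem} is a pair $(\ell,\sigma)$ where $\sigma$ is the set of strings of
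length at most $\ell$ in some member of $\OO$.

\begin{Definition}
Consider a stem $(\ell,\sigma)$ and a column number $c$. Let $B$ be a set of
structures of one cardinality $n>\ell$. A \emph{$B$-oracle} is a member of $\OO$
that agrees with $\sigma$ up to length $\ell$, and whose longer members
beginning with $1$ are exactly the strings $1^c0A$ with $A\in B$.

An oracle machine $N$ and a polynomial $T$ form a \emph{black box} over
$(\ell,\sigma,c)$ if the following holds for all $n>\ell$, all such $B$ and all
$B$-oracles $O$.
\begin{enumerate}
\item[(i)] If $N^O$ halts on two isomorphic structures of cardinality $n$, it
gives the same answer on both.
\item[(ii)] If $B$ is closed under isomorphisms then, for every $A$ of
cardinality $n$, $N^O$ decides within $T(n)$ steps whether $A\in B$.
\end{enumerate}
Notice that (i) applies to arbitrary sets $B$.
\end{Definition}

The next proof follows the pattern of Sipser's construction of oracles without
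complete sets [S].

\begin{Lemma}\label{box}
Suppose that, relative to every $O\in\OO$, some P-bounded logic captures PTIME.
Then there is a black box. If all these logics can be taken clocked, there is a
black box whose machine is clocked.
\end{Lemma}

\begin{proof}
An \emph{enumerator} is an oracle machine that prints a list of oracle machines.
For the second assertion, we consider only enumerators whose outputs are read as
clocked machines. Assume that there is no black box of the required kind. We
construct an oracle in $\OO$ that defeats every enumerator.

A \emph{condition} is a nonempty set $X\subseteq\OO$ specified by a stem
$(\ell,\sigma)$ and a finite set $F$ of column numbers. It consists of the
members of $\OO$ that agree with $\sigma$ up to length $\ell$ and whose columns
with numbers in $F$ are closed under isomorphisms. To \emph{freeze} finitely
many answers of an oracle $O\in X$ means to pass to a longer stem of $O$ that
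covers those answers. Fairness and closure under isomorphisms are conjunctions
of requirements on finitely many answers each. Hence conditions are closed in
the Cantor space, and a decreasing sequence of conditions has a nonempty
intersection.

We build such a sequence, starting from any condition. There is one task for
every enumerator $E$, and one for every triple $(E,N,T)$ where $N$ is a machine
of the appropriate kind and $T$ is a nonzero polynomial with natural
coefficients. Order the tasks so that $E$ precedes all $(E,N,T)$. Below, $X$ is
the current condition.

\emph{Task $E$.} Suppose that, for some $O\in X$, $E^O$ prints a machine which,
with oracle $O$, gives different answers on two isomorphic structures. Freeze
the answers used in these three finite computations, and call $E$ \emph{dead}.

Otherwise put $X_E=X$, choose $c_E>\ell$ outside $F$, and add $c_E$ to $F$. We
check that the new set is nonempty. Extend $\sigma$ without adding any strings
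that begin with $1$; in the fair case, choose the remaining samples one after
another by Lemma~\ref{good}. Column $c_E$ is then empty. The other columns in
$F$ remain closed, because isomorphic structures have codes of equal length.

\emph{Task $(E,N,T)$.} Do nothing if $E$ is dead or if $E^O$ prints $N$ for no
$O\in X$. Otherwise freeze the answers used in one computation that prints $N$.
Let $(\ell,\sigma)$ be the resulting stem, and consider $B$-oracles over
$(\ell,\sigma,c_E)$. Each of them makes $E$ print $N$. Each of them belongs to
$X_E$, because $X_E$ does not restrict column $c_E$ and the other columns are
empty beyond the stem. Since $E$ is not dead, (i) holds.

By our assumption, (ii) fails for some $n$, some closed set $B$, some $B$-oracle
$O$ and some $A$. As $B$ is closed, $O$ belongs to the current condition. Freeze
its answer on $1^{c_E}0A$ and the answers used in the first $T(n)$ steps of
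$N^O$ on $A$.

Now let $O$ belong to all the conditions. Take a logic that captures PTIME
relative to $O$, and let $E^O$ list the translations of its sentences in our
vocabulary. Sentences respect isomorphisms, so $E$ is not dead. Column $c_E$ of
$O$ is closed under isomorphisms and is decidable in polynomial time with oracle
$O$. Hence $E^O$ prints a machine $N$ that decides this column within some
polynomial time $T$. But Task $(E,N,T)$ has made that impossible.
\end{proof}

\subsection{Isomorphism and Canonization}

\begin{Theorem}\label{iso}
Suppose that, relative to every oracle, some P-bounded logic captures PTIME.
Then graph isomorphism is in BPP. If (D) holds as well, then graphs have a
polynomial-time canonical labelling.
\end{Theorem}

The two conclusions and the hypothesis (D) are unrelativized. In particular,
Gurevich's conjecture holds relative to some oracle unless graph isomorphism is
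in BPP.

\begin{proof}
Apply Lemma~\ref{box} to the family of all oracles, and let $N,T$ be the black
box. Write $N^B$ for $N$ equipped with the $B$-oracle that has no strings
beginning with $0$ beyond the stem. For $A$ of cardinality $n>\ell$, let $Q(A)$
be the set of structures $Z$ of cardinality $n$ such that $N^\emptyset$ queries
$1^c0Z$ on input $A$. By (ii), $Q(A)$ has at most $T=T(n)$ members and is
computable in polynomial time without any oracle. Put
\[ v(A,Z)=\Prob_\pi[Z\in Q(\pi A)]. \]
This depends only on $Z$ and the isomorphism type of $A$, and
$\sum_Zv(A,Z)\leq T$.

\begin{Claim}\label{heavy}
Every $A$ of cardinality greater than $\ell$ has a copy $Z$ with
$v(A,Z)\geq1/T$.
\end{Claim}

\begin{proof}
As in [BI], we make an accepting and a rejecting computation meet. Let $B$ be
the set of all copies of $A$, and let $S$ be the set of members of $B$ about
which $N^B$ queries column $c$ on input $A$. By (ii), this computation accepts
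and $S$ has at most $T$ members. The computation of $N^S$ on $A$ is the same, so
it accepts too.

Suppose that $Q(\pi A)$ is disjoint from $S$. Then $N^S$ and $N^\emptyset$ have
the same computation on $\pi A$, and by (ii) it rejects. This contradicts (i).
Thus every $Q(\pi A)$ meets $S$, and some $Z\in S$ has $v(A,Z)\geq1/T$.
\end{proof}

We do not yet know how to recognize the copies of $A$ among the members of
$Q(A)$. To avoid this problem, we use exponentially many structures. Let
$G_0,G_1$ be graphs with $m$ vertices, where $m$ is large, and put $n=m^2$. For
$x\in\{0,1\}^m$, let $A_x$ be the disjoint union of $G_{x_1},\ldots,G_{x_m}$,
with the second relation comparing the indices of the summands. If $G_0$ and
$G_1$ are isomorphic, then so are all the $A_x$. Otherwise the $A_x$ are
pairwise nonisomorphic.

Put $\e=1/(8T)$ and write $A_0$ for $A_{0\ldots0}$. The isomorphism test is as
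follows.
\begin{enumerate}
\item Choose $x$ at random. Choose $nT$ random permutations $\pi$ and collect
the members of the sets $Q(\pi A_x)$.
\item For every collected $Z$, estimate $v(A_x,Z)$ and $v(A_0,Z)$ by sampling.
\item Answer ``nonisomorphic'' exactly when the two estimates for some $Z$
differ by more than $2\e$.
\end{enumerate}
With polynomially many samples, all estimates are within $\e$ with probability
$1-o(1)$. If the graphs are isomorphic then $v(A_x,Z)=v(A_0,Z)$ for all $Z$, and
accurate estimates give the right answer.

Suppose that the graphs are not isomorphic. For each $x$, fix a copy $Z_x$ of
$A_x$ as in Claim~\ref{heavy}. These copies are distinct, so at most $8T^2$ of
the $2^m$ strings $x$ have $v(A_0,Z_x)>\e$. Step~1 misses $Z_x$ with probability
at most $(1-1/T)^{nT}\leq e^{-n}$. Hence, with probability $1-o(1)$, the
structure $Z_x$ is collected and its two estimates differ by at least
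$8\e-\e-2\e=5\e$. This proves that graph isomorphism is in BPP.

Now assume (D). Then graph isomorphism is in P. By the standard reductions, we
can test structures for isomorphism, and find isomorphisms, in polynomial time.
Let $\kappa(A)$ be the set of copies of $A$ in $Q(A)$ if $n>\ell$, and the empty
set otherwise. This is a copier of width $T$. By Claim~\ref{heavy} and
Theorem~\ref{lead}, $A^*\neq\bot$ whenever $n>\ell$. Computing an isomorphism
from $A$ to $A^*$ gives a canonical labelling. The finitely many smaller
structures are handled by a table.
\end{proof}

\begin{Corollary}
Assume (D). The following statements are equivalent.
\begin{enumerate}
\item Graphs have a polynomial-time canonical labelling.
\item Relative to every oracle, some clocked logic captures PTIME.
\item Relative to every oracle, some P-bounded logic captures PTIME.
\end{enumerate}
\end{Corollary}

\begin{proof}
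The implication from 1 to 2 is the known one. By the usual coding of structures
as graphs, a canonical labelling of graphs gives canonical copies of pairs
$(A,\ba)$ in every vocabulary. Take clocked oracle machines as formulas, and run
them on the canonical copy. Clearly 2 implies 3, and 3 implies 1 by
Theorem~\ref{iso}.
\end{proof}

Finally we ask whether (D) can supply the clocks. A \emph{canonical form} is a
function that maps every numbered graph to a copy that depends only on its
isomorphism type.

\begin{Theorem}\label{pivot}
At least one of the following statements is true.
\begin{enumerate}
\item There is an oracle relative to which (D) holds and a P-bounded logic
captures PTIME, but no clocked logic does.
\item A canonical form of graphs is computable in polynomial time with
polynomial advice and with an oracle for graph isomorphism.
\end{enumerate}
\end{Theorem}

\begin{proof}
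Suppose that the first statement fails. Then, relative to every fair oracle,
some clocked logic captures PTIME. Lemma~\ref{box}, applied to the family of
fair oracles, gives a black box $N,T$ with $N$ clocked. Enlarge $T$ so that it
bounds the running time of $N$ with every oracle.

Fix $n>\ell$. Let $Z_0,\ldots,Z_{J-1}$ be the structures of cardinality $n$ in
lexicographic order, where $J=2^{2n^2}$. For an isomorphism class $I$ of such
structures and for $0\leq t\leq J$, put
\[ B(I,t)=\{Z_j\in I : j<t\}. \]

\begin{Claim}
There are fair $B(I,t)$-oracles $O(I,t)$ that all store the same samples.
\end{Claim}

\begin{proof}
Only the samples beyond the stem remain to be chosen; no other new strings
beginning with $0$ are put into the oracles. The samples inside the stem are
good, because the stem comes from a fair oracle. Choose the others by induction
on $s$. When the $s$-sample is to be chosen, the oracles have been defined on
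all strings of length at most $s$. If $s<2n^2$, they all agree on those strings.
If $s\geq2n^2$, there are at most $J(J+1)\leq2^{3s}$ pairs $(I,t)$. In either
case Lemma~\ref{good} gives a sample that is good for all of them.
\end{proof}

The advice for cardinality $n$ consists of the $s$-samples with $s\leq T(n)$.
Given $A\in I$, let $g(t)$ be $1$ if $N$ accepts $A$ with oracle $O(I,t)$, and
$0$ otherwise. We can compute $g(t)$ in polynomial time from the advice and from
tests of isomorphism with $A$; these tests reduce to graph isomorphism. By (i),
the function $g$ depends only on $I$. By (ii), $g(0)=0$ and $g(J)=1$.

Binary search finds $t<J$ with $g(t)=0$ and $g(t+1)=1$. The search consults only
$g$, so $t$ depends only on $I$. The oracles $O(I,t)$ and $O(I,t+1)$ must
differ, and therefore $Z_t\in I$. Thus $A\mapsto Z_t$ is a canonical form.
\end{proof}

\section*{References}

\begin{description}

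\item[B]\ \
L\'aszl\'o Babai, ``Canonical Form for Graphs in Quasipolynomial Time:
Preliminary Report'', Proc.\ 51st ACM Symp.\ on Theory of Computing, 2019,
1237--1246.

\item[BI]\ \
Manuel Blum and Russell Impagliazzo, ``Generic Oracles and Oracle Classes'',
Proc.\ 28th IEEE Symp.\ on Foundations of Computer Science, 1987, 118--126.

\item[BL]\ \
L\'aszl\'o Babai and Eugene M. Luks, ``Canonical Labeling of Graphs'', Proc.\
15th ACM Symp.\ on Theory of Computing, 1983, 171--183.

\item[CF]\ \
Yijia Chen and J\"org Flum, ``On $p$-Optimal Proof Systems and Logics for
PTIME'', Proc.\ ICALP 2010; see also ECCC Report TR10-008.

\item[CFI]\ \
Jin-Yi Cai, Martin F\"urer and Neil Immerman, ``An Optimal Lower Bound on the
Number of Variables for Graph Identification'', Combinatorica 12 (1992),
389--410.

\item[CH]\ \
Ashok Chandra and David Harel, ``Structure and Complexity of Relational
Queries'', J. Comput.\ System Sci.\ 25 (1982), 99--128.

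\item[DD]\ \
Anatole Dahan and Anuj Dawar, ``Relativization of Gurevich's Conjectures'',
arXiv:2002.03725, 2020.

\item[EG]\ \
Kord Eickmeyer and Martin Grohe, ``Randomisation and Derandomisation in
Descriptive Complexity Theory'', Logical Methods in Computer Science 7 (3:14),
2011.

\item[G]\ \
Yuri Gurevich, ``Logic and the Challenge of Computer Science'', in Current
Trends in Theoretical Computer Science (ed.\ E. B\"orger), Computer Science
Press, 1988, 1--57.

\item[Go]\ \
Oded Goldreich, ``In a World of P $=$ BPP'', in Studies in Complexity and
Cryptography, Springer LNCS 6650, 2011, 191--232.

\item[Gr1]\ \
Martin Grohe, ``The Quest for a Logic Capturing PTIME'', Proc.\ 23rd IEEE Symp.\
on Logic in Computer Science, 2008, 267--271.

\item[Gr2]\ \
Martin Grohe, ``Fixed-Point Definability and Polynomial Time on Chordal Graphs
and Line Graphs'', arXiv:1001.2572, 2010.

\item[GS]\ \
Yuri Gurevich and Saharon Shelah, ``On Finite Rigid Structures'', J. Symbolic
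Logic 61 (1996), 549--562; arXiv:math/9411236.

\item[I1]\ \
Neil Immerman, ``Relational Queries Computable in Polynomial Time'', Information
and Control 68 (1986), 86--104.

\item[I2]\ \
Neil Immerman, ``Languages that Capture Complexity Classes'', SIAM J. Comput.\
16 (1987), 760--778.

\item[IW]\ \
Russell Impagliazzo and Avi Wigderson, ``P $=$ BPP if E Requires Exponential
Circuits: Derandomizing the XOR Lemma'', Proc.\ 29th ACM Symp.\ on Theory of
Computing, 1997, 220--229.

\item[KuM]\ \
Eyal Kushilevitz and Yishay Mansour, ``Learning Decision Trees Using the Fourier
Spectrum'', SIAM J. Comput.\ 22 (1993), 1331--1348.

\item[KvM]\ \
Adam Klivans and Dieter van Melkebeek, ``Graph Nonisomorphism Has Subexponential
Size Proofs Unless the Polynomial-Time Hierarchy Collapses'', SIAM J. Comput.\
31 (2002), 1501--1526.

\item[La]\ \
Richard Ladner, ``On the Structure of Polynomial Time Reducibility'', J. ACM 22
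(1975), 155--171.

\item[Li]\ \
Moritz Lichter, ``Separating Rank Logic from Polynomial Time'', J. ACM 70
(2023); arXiv:2104.12999.

\item[NRV]\ \
Alan Nash, Jeffrey Remmel and Victor Vianu, ``PTIME Queries Revisited'', Proc.\
ICDT 2005, Springer LNCS 3363, 274--288.

\item[O]\ \
OpenAI, ``Choiceless Polynomial Time with Counting Does Not Capture Polynomial
Time'', preprint, github.com/openai/math, September 2026.

\item[S]\ \
Michael Sipser, ``On Relativization and the Existence of Complete Sets'', Proc.\
ICALP 1982, Springer LNCS 140, 523--531.

\item[V]\ \
Moshe Vardi, ``The Complexity of Relational Query Languages'', Proc.\ 14th ACM
Symp.\ on Theory of Computing, 1982, 137--146.

\end{description}

\end{document}
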